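\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ot}{\otimes}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Free orthogonal quantum group factors]{Free orthogonal quantum group factors far from Kac type are free Araki--Woods factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $N\ge3$ and every parameter matrix $F$ of size $N$ outside a compact set, we prove that the von Neumann algebra of the free orthogonal quantum group $O_F^+$ is a free Araki--Woods factor. This is the opposite of what happens in the Kac case, and it classifies these algebras up to isomorphism.
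\end{abstract}
\maketitle

\section{Introduction}

Let $F\in GL_N(\C)$ satisfy $F\bar F=\pm1$. The \emph{free orthogonal quantum group} $O_F^+$ of A.~Van Daele and S.~Wang \cite{VW} is given by the $*$-algebra $\Pol(O_F^+)$ generated by the entries of an $N\times N$ unitary matrix $u$ with $u=F\bar uF^{-1}$. Its coproduct is $\Delta(u_{ij})=\sum_ku_{ik}\ot u_{kj}$. The GNS construction for the Haar state $h$ produces a von Neumann algebra $L^\infty(O_F^+)$. The state $h$ is a trace exactly when $F$ is unitary. This is the \emph{Kac case}, which includes $O_N^+=O_{1_N}^+$. For $N=2$ the algebra is of type I. For $N\ge3$ it is not injective, and a basic problem is to identify it. The natural candidates come from free probability.

\begin{defn}
A \emph{generator of weight $\mu>0$} is a nonzero multiple of $\ell_1+\sqrt\mu\,\ell_2^*$, where $\ell_1,\ell_2$ are orthogonal creation operators on a full Fock space with its vacuum state. Semicircular elements also count as generators of weight $1$. For a countable subgroup $\Lambda\ne\{1\}$ of $\mathbb R_{>0}$, let $\Gamma_\Lambda$ be the von Neumann algebra of a free family containing countably infinitely many generators of each weight in $\Lambda$. This is D.~Shlyakhtenko's almost periodic \emph{free Araki--Woods factor} \cite{Sh97}, with its free quasi-free state.
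\end{defn}

T.~Banica and B.~Collins \cite{BaCo} showed that the normalized generators of $O_N^+$ are asymptotically free and semicircular, and M.~Brannan \cite{Br} proved that the convergence is strong. M.~Brannan and K.~Kirkpatrick \cite{BK} obtained the generators of free Araki--Woods factors as limits of those of $O_F^+$. For fixed $F$, the algebras share many properties with these limits, such as solidity \cite{VV} and the completely contractive approximation property \cite{DFY}. Exact isomorphisms are known for the free \emph{unitary} quantum groups of size $2$ \cite{Ba97,DC}. For the orthogonal ones, the known answer is negative.

\begin{thm}[M.~Brannan and R.~Vergnioux \cite{BV}]\label{thm:BV}
For $N\ge3$, the factor $L^\infty(O_N^+)$ is strongly $1$-bounded. In particular, it is not a free group factor.
\end{thm}

We show that the answer is reversed far from the Kac case. Let $\Lambda_F$ be the group generated by the products $\rho_i\rho_j$ of two eigenvalues of $F^*F$.

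\begin{thm}\label{thm:main}
For each $N\ge3$ there is a constant $C_N>1$ with the following property. If $F\in GL_N(\C)$, $F\bar F=\pm1$ and $\|F\|\ge C_N$, then there is a state-preserving isomorphism
\[ (L^\infty(O_F^+),h)\cong\Gamma_{\Lambda_F}. \]
\end{thm}

The excluded matrices form a compact set, and no condition is placed on the multiplicities or relative sizes of the eigenvalues. To our knowledge, no $L^\infty(O_F^+)$ with $N\ge3$ had been identified with a known factor before. We do not decide the non-Kac matrices with $\|F\|<C_N$.

Write $Q=L^\infty(O_F^+)$. The key ingredient is a solution of the linearized relations of $O_F^+$ with values in the coarse bimodule. It has no analogue in the Kac case, where the corresponding $L^2$-cohomology vanishes \cite{Ve12}. This solution generates flows on free products of $Q$, and by composing many short flows we obtain a discrete Brownian motion of $u$. We use this motion twice. Over long times, a suitable coupling makes $u$ nearly a function of the driving noise, which gives $Q*\Gamma_{\Lambda_F}\cong\Gamma_{\Lambda_F}$. Over short times, certain long words become functions of the noise while $u$ hardly moves, which gives $Q*\Gamma_{\Lambda_F}\cong Q$. Theorem \ref{thm:BV} shows that the second statement is a purely non-Kac phenomenon.

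Several ideas come from earlier work. State-preserving flows go back to D.~Voiculescu \cite{Vo}. Flows driven by a cocycle and a free variable, which move a long word while almost fixing the generators, are the mechanism in OpenAI's isomorphism of the free group factors \cite{OAI}. The limiting argument in Lemma \ref{lem:intertwine} follows \cite{OAI} and \cite{Sh26}. The coupling imitates the coupling of Brownian motions under positive Ricci curvature \cite{Ke}, and its use resembles Vershik's standardness criterion \cite{ES}. The linearized relations are those of \cite{Ve12,BV}.

Section \ref{sect:prelim} collects the estimates we need. Theorem \ref{thm:main} is proved in Section \ref{sect:main}, and Section \ref{sect:appl} gives the classification and some remarks.

\section{Preliminaries on $O_F^+$}\label{sect:prelim}

Von Neumann algebras come with a faithful normal state $\vp$. Subalgebras are invariant under its modular group $\sigma$, free products are reduced, and isomorphisms and conditional expectations preserve states. Distances refer to $\|x\|_2=\vp(x^*x)^{1/2}$. For columns and matrices, $\|\cdot\|_2^2$ is summed over the entries. An element $x$ is \emph{homogeneous of weight} $\mu(x)$ if $\sigma_t(x)=\mu(x)^{\ii t}x$. In that case $\vp(xy)=\mu(x)\vp(yx)$.

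\subsection{Peter--Weyl theory}
Put $A=\Pol(O_F^+)$, $\Lambda=\Lambda_F$ and $I=\{1,\dots,N\}$. By \cite[Section 5]{BDV}, we may assume that $A$ is defined by the unitarity of $u$ and the relations
\begin{equation}\label{eq:real}
u_{ij}^*=\epsilon_i\epsilon_j(\rho_j/\rho_i)^{1/2}u_{\bar i\bar j}.
\end{equation}
Here $i\mapsto\bar i$ is an involution, the $\rho_i=\rho_{\bar i}^{-1}$ are the eigenvalues of $F^*F$, and the $\epsilon_i$ are signs with $\epsilon_i\epsilon_{\bar i}$ constant. The element $u_{ij}$ has weight $\rho_i\rho_j$. Let $\lambda=\rho_1$ be the largest eigenvalue, and set
\[ d=\sum_i\rho_i=q+q^{-1}\quad(0<q<1),\qquad d_n=\frac{q^{-n-1}-q^{n+1}}{q^{-1}-q},\qquad \omega_i=\rho_i/d. \]

By \cite{Ba96}, the irreducible representations $u^n$ are the restrictions of $u^{\ot n}$ to the subspaces $H_n\subset(\C^I)^{\ot n}$ killed by all contractions of adjacent factors with $\sum_i\epsilon_i\rho_i^{1/2}e_i\ot e_{\bar i}$. Let $p_n$ be the projection onto $H_n$, and let $\rho$ denote the tensor powers of $\mathrm{diag}(\rho_i)$. The coefficients $u^n_{\xi\eta}$, with $\xi,\eta\in H_n$, span the space $A_n$ of elements of \emph{spin} $n$. These spaces are orthogonal, and $A_n$ is a Hilbert tensor product with
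\begin{equation}\label{eq:schur}
\|u^n_{\xi\eta}\|_2^2=d_n^{-1}\|\rho^{-1/2}\xi\|^2\|\eta\|^2,\qquad
\|(u^n_{\xi\eta})^*\|_2^2=d_n^{-1}\|\xi\|^2\|\rho^{1/2}\eta\|^2 .
\end{equation}
Let $t_r\in H_r\ot H_r$ be the invariant unit vector. Put $l=n+m-2r$ and $\tau_r=p_l(1\ot t_r^*\ot1)$. The projection of $H_n\ot H_m$ onto its copy of $H_l$ is $c_r^{n,m}\tau_r^*\tau_r$, so that
\begin{equation}\label{eq:fusion}
u^n_{\xi\eta}u^m_{\xi'\eta'}=\sum_{r=0}^{\min(n,m)}c_r^{n,m}\,u^{l}_{\tau_r(\xi\ot\xi'),\,\tau_r(\eta\ot\eta')}.
\end{equation}
The constants depend only on $q$. As in the proof of \cite[Lemma 3.1]{Br}, they are
\[ c_r^{n,m}=\prod_{s=1}^r\frac{(1-q^{2s+2})(1-q^{2(n-r+s)})(1-q^{2(m-r+s)})}{(1-q^{2(l+1+s)})(1-q^{2s})^2}. \]
They are uniformly bounded for $q\le1/2$, and $c^{n,n}_{n-r}$ converges as $n\to\infty$. We also use the following estimate from the appendix of \cite{VV}:
\begin{equation}\label{eq:VV}
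\|(p_{l+m}\ot1_n)(1_l\ot p_{m+n})-p_{l+m+n}\|\le C(q)\,q^m .
\end{equation}

\subsection{A rapid decay estimate}
From now on, fix $N\ge3$ and $\omega_*>0$. We assume that there is a nonempty set $I_+\subset I$ such that
\begin{equation}\label{eq:H}
\omega_a\ge\omega_*\ \ (a\in I_+),\qquad \omega_j\le\ve^2\ \ (j\notin I_+),\qquad d^{-1}\le\ve^2 ,
\end{equation}
where $\ve$ is sufficiently small in terms of $N$ and $\omega_*$. Constants $C$ depend only on $N$ and $\omega_*$ unless stated otherwise. The indices in $I_+$, in $I_-=\overline{I_+}$ and in the remaining set $I_0$ are called \emph{top}, \emph{bottom} and \emph{middle}. As indices, $a,b,c,f$ are always top.

A word $\mathbf i=i_1\cdots i_n$ is \emph{reduced} if $i_{s+1}\ne\bar i_s$ for all $s$. Then $e_{\mathbf i}\in H_n$. Writing $\bar{\mathbf i}=\bar i_n\cdots\bar i_1$ and $\rho_{\mathbf i}=\prod_s\rho_{i_s}$, we have
\begin{equation}\label{eq:contract}
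t_n^*(e_{\mathbf i}\ot\eta)=\pm(\rho_{\mathbf i}/d_n)^{1/2}\langle\eta,e_{\bar{\mathbf i}}\rangle\qquad(\eta\in H_n).
\end{equation}
A monomial $z=u_{i_1j_1}\cdots u_{i_nj_n}$ is \emph{reduced} if $\mathbf i$ and $\mathbf j$ are. Left multiplication by $z$ splits as $\sum_rz^{(r)}$ according to \eqref{eq:fusion}. Put $\alpha=u_{\bar1\bar1}$, so that $\alpha^*=u_{11}$. The next lemma is a weighted form of Vergnioux's rapid decay inequality \cite{Ve07}; compare \cite{VV}.

\begin{lem}\label{lem:RD}
Let $z$ be a reduced monomial, and let $\mu_r$ be the weight of the product of its last $r$ letters. Then $\|z^{(r)}\|\le C\mu_r^{1/2}\|z\|_2$. If $z=\alpha^n$, or $z=u_{\bar aj}$ with $j\notin I_+$, then $z^*z\ge\frac12\|z\|_2^2$.
\end{lem}

\begin{proof}
Split $\mathbf i=\mathbf i'\mathbf i''$ and $\mathbf j=\mathbf j'\mathbf j''$ before the last $r$ letters. By \eqref{eq:contract}, the map $\eta\mapsto\tau_r(e_{\mathbf j}\ot\eta)$ has squared norm at most $\rho_{\mathbf j''}/d_r$. For the norm $\|\rho^{-1/2}\cdot\|$, the map $\xi\mapsto\tau_r(e_{\mathbf i}\ot\xi)$ has squared norm at most $\rho_{\mathbf i'}^{-1}/d_r$. Since $d_md_l^{-1}d_r^{-2}\le C/d_n$, the first claim follows from \eqref{eq:schur}.

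In the two special cases, $\sum_{r\ge1}\|z^{(r)}\|\le C\ve\|z\|_2$. By \eqref{eq:contract}, the part of $e_{\mathbf j}\ot\eta$ outside $H_{n+m}$ has norm at most $C\ve\|\eta\|$, and likewise for $\mathbf i$. As $d_nd_m\ge d_{n+m}$, the operator $z^{(0)}$ is bounded below by $(1-C\ve)\|z\|_2$.
\end{proof}

\subsection{Noise}
A \emph{noise} is the algebra $\Gamma$ of a countable free family of generators with weights in $\Lambda$. Clearly $\Gamma*\Gamma_\Lambda\cong\Gamma_\Lambda$. For any $M$, the space $L^2(M*\Gamma)$ is the full Fock space over the \emph{first chaos} $\mc H$, which is the closed span of $MxM$ for $x$ a generator or the adjoint of one. As a bimodule, $\mc H$ is a multiple of $L^2(M)\ot L^2(M)$. We use two standard facts on operator-valued semicircular systems \cite{Sh99}; see also \cite{KW}.

\begin{itemize}
\item[(N1)] A homogeneous $\xi\in\mc H$ for which $E_M(\xi^*\xi)$ and $E_M(\xi\xi^*)$ are bounded lies in $M*\Gamma$. The joint distribution of such elements with $M$ is determined by the covariances $E_M(\xi z\xi')$, $z\in M$.
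\item[(N2)] An $M$-bimodular unitary of $\mc H$ commuting with the modular group and the modular conjugation $J$ extends to an automorphism of $M*\Gamma$ fixing $M$.
\end{itemize}
Suppose that $s\in\mc H$ has the covariances of a generator $s'$ and is orthogonal to $Ms'M$ and $Ms'^*M$. By (N2), an automorphism fixing $M$ then exchanges $s$ and $s'$.

\subsection{Covariant columns}
Let $M$ carry a state-preserving action $\Delta:M\to Q\bar\ot M$ of $O_F^+$ and contain an equivariant copy of $Q$. Let $M^G$ be the fixed point algebra. We extend the action to $M*\Gamma$ by making $\Gamma$ invariant.

A column $z=(z_i)_{i\in I}$ is \emph{covariant} if $\Delta z_i=\sum_ku_{ik}\ot z_k$. It has \emph{type} $j$ if moreover each $z_i$ has weight $\rho_i\rho_j$. The column $u_j$ of $u$ is an example. A covariant column is a sum $\sum_lu_ly_l$ with $y_l=u_l^*z$ invariant, and $\|z\|_2^2=\sum_l\|y_l\|_2^2$. For type $j$, \eqref{eq:schur} gives
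\begin{equation}\label{eq:col}
\vp(z_i^*z_k)=\delta_{ik}\,\omega_{\bar i}\|z\|_2^2,\qquad \vp(z_iz_k^*)=\delta_{ik}\,\omega_j\|z\|_2^2 .
\end{equation}
Hence $(\Theta_jz)_{\bar i}=\epsilon_i\epsilon_j(\rho_i/\rho_j)^{1/2}z_i^*$ defines an antilinear isometry from type $j$ to type $\bar j$, with inverse $\Theta_{\bar j}$. By \eqref{eq:real},
\begin{equation}\label{eq:theta}
\Theta_j(u_ly)=\epsilon_j\epsilon_l(\rho_l/\rho_j)^{1/2}\,y^*u_{\bar l}
\end{equation}
for invariant $y$ of weight $\rho_j/\rho_l$.

For invariant $y$, put $\Psi_{ml}(y)=u_m^*yu_l$. We have $\vp(yx)=\vp(y)h(x)$ for $x\in Q$. Together with the KMS condition and \eqref{eq:real}, this gives $\vp(\Psi_{ml}(y))=\delta_{ml}\vp(y)$. It follows that $\|yu_l\|_2=\|y\|_2$ and that $\Psi_{ml}$ is an $L^2$-contraction. The same computation gives its Hilbert space adjoint:
\begin{equation}\label{eq:adj}
\Psi_{ml}^\dagger=\epsilon_m\epsilon_l(\rho_m/\rho_l)^{1/2}\Psi_{\bar m\bar l}.
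\end{equation}
Let $\mc K\subset\mc H$ be the closed span of $M^GxM^G$, for $x$ a generator or the adjoint of one.

\begin{lem}\label{lem:koop}
The following hold on the invariant part of $\mc H$.
\begin{enumerate}
\item $\|\Psi_{ml}\|\le C\ve$ if $m\notin I_+$ and $l\notin I_-$.
\item $\|\Psi_{ab}^\dagger\Psi_{cf}-\omega_a\delta_{ac}\delta_{bf}\|\le C\ve$.
\item $\|\Psi_{ml}(y)\|_2^2=\omega_m\|y\|_2^2$ for $y\in\mc K$.
\end{enumerate}
\end{lem}

\begin{proof}
Both $AM^G$ and $M^GA$ span dense subspaces of $M$. Averaging over the action, we see that the invariant part of $\mc H$ is spanned by the vectors $(u^n\xi)^*y(u^n\eta)$ with $y\in\mc K$. By freeness and \eqref{eq:schur}, different $n$ are orthogonal, and the $n$-th space is a Hilbert tensor product with squared norm $d_n^{-1}\|\rho^{1/2}\xi\|^2\|\eta\|^2\|y\|_2^2$. This proves (3).

Write $\Psi_{ml}=\Psi^+_{ml}+\Psi^-_{ml}$ for the parts that raise and lower $n$. In orthonormal coordinates,
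\[ \Psi_{ml}^+=(\rho_md_n/d_{n+1})^{1/2}\,\bar R_m\ot R_l\ot1,\qquad R_l\eta=p_{n+1}(\eta\ot e_l). \]
Thus $\|\Psi^+_{ml}\|^2\le2\omega_m$, and \eqref{eq:adj} gives $\|\Psi^-_{ml}\|^2\le2\omega_{\bar l}$. This proves (1). For (2), note that $d\,d_n/d_{n+1}=1+O(\ve)$ and that $\|R_a\eta-\eta\ot e_a\|\le C\omega_{\bar a}^{1/2}\|\eta\|\le C\ve\|\eta\|$.
\end{proof}

\subsection{An intertwining lemma}

\begin{lem}\label{lem:intertwine}
Let $M_1,M_2$ be generated by countable sets of homogeneous elements. Suppose that for all finite subsets $K_1,K_2$ of these sets and all $\gamma>0$, some automorphism $\beta$ of $M=M_1*M_2$ satisfies
\[ \|\beta(x)-x\|_2<\gamma\quad(x\in K_1),\qquad \dist(y,\beta(M_1))<\gamma\quad(y\in K_2). \]
Then $M_1\cong M$.
\end{lem}

\begin{proof}
Automorphisms and conditional expectations preserve weights and do not increase norms. Products and adjoints are $L^2$-continuous on bounded sets of elements of given weights. So the hypothesis holds for all finite $K_1\subset M_1$ and $K_2\subset M$.

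Fix $L^2$-dense sequences $(x_i)$ in $M_1$ and $(y_i)$ in $M$. Inductively choose $\theta_n=\theta_{n-1}\beta_n$ and $x_{n,i}\in M_1$, for $i\le n$, with $\|\theta_n(x_{n,i})-y_i\|_2<1/n$. We can require that $\beta_n$ moves $x_1,\dots,x_n$ and all $x_{m,i}$ with $m<n$ by less than $2^{-n}$. The maps $\theta_n|_{M_1}$ then converge pointwise to a state-preserving embedding that commutes with the modular groups. Its range is $L^2$-dense, so it is onto.
\end{proof}

\section{Main Result}\label{sect:main}

We first construct a derivation of $A$ and integrate it. We then use the resulting flows to verify the hypothesis of Lemma \ref{lem:intertwine} in both directions.

\subsection{Solving the linearized relations}
Put $\omega_+=\sum_a\omega_a$. Let $\Gamma_0$ be the noise generated by the entries of an $I\times I$ matrix $X$ and of a self-adjoint $I_+\times I_+$ matrix $Y$. These entries are free generators, apart from the relations $Y_{ab}^*=Y_{ba}$, and
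\[ \vp(X_{lj}^*X_{lj})=\omega_l,\qquad \vp(X_{lj}X_{lj}^*)=\omega_j,\qquad \vp(Y_{ab}^*Y_{ab})=\omega_a/\omega_+ . \]
No entry of $X$ is self-adjoint.

Let $M$ be as in Section 2.4. On $I_+\times I_+$ matrices define $\tau(x)=\sum_a\omega_a\vp(x_{aa})/\omega_+$, and put $\|V\|_\tau^2=\tau(V^*V)$. Let $\mc B(M)$ consist of the matrices whose $(a,b)$ entry lies in $M^G$ and has weight $\rho_b/\rho_a$. It is a finite von Neumann algebra with trace $\tau$.

We have $E_M(YxY)=\tau(x)$. Hence $gYg^*$ has the same covariances over $M$ as $Y$, for every unitary $g\in\mc B(M)$. The matrix $S=uX$ has covariant columns. Unitarity and \eqref{eq:real} give
\[ E_M(S_{ij}^*zS_{kl})=\delta_{ik}\delta_{jl}\,\omega_{\bar i}\vp(z),\qquad E_M(S_{ij}zS_{kl}^*)=\delta_{ik}\delta_{jl}\,\omega_j\vp(z)\qquad(z\in M). \]
By (N1), the entries of $S$ and $gYg^*$ therefore generate a noise that is free from $M$. Together with $M$, it generates $M*\Gamma_0$.

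Call an $I\times I$ matrix $\zeta$ over $\mc H$ \emph{admissible} if its $j$-th column is covariant of type $j$. Put $(\Theta\zeta)_{\bar j}=\Theta_j\zeta_j$, and call $\zeta$ \emph{real} if $\Theta\zeta=\zeta$. Let $U$ be the matrix of top columns of $u$. We start from the real admissible matrix
\[ \zeta^0_j=\tfrac1{\sqrt2}(S_j+\Theta_{\bar j}S_{\bar j})\quad(j\in I_0),\qquad \zeta^0_a=(\ii UY)_a,\qquad \zeta^0_{\bar a}=\Theta_a\zeta^0_a . \]

\begin{prop}\label{prop:cocycle}
There is a real admissible matrix $\zeta=\zeta^0+\zeta^{\mathrm c}$ over $Q*\Gamma_0$ with $u^*\zeta+\zeta^*u=0$ and the following properties.
\begin{enumerate}
\item $\zeta^{\mathrm c}=\sum_{m\ge1}\zeta^m$, where $\zeta^m$ is admissible, has degree at most $Cm$ in $u$, and satisfies $\|\zeta^m\|_2\le(C\ve)^m$.
\item Let $\tilde u$ generate a second equivariant copy of $Q$ in $M$, and let $\tilde Y=vYv^*$ with $v\in\mc B(M)$ unitary. If $\tilde\zeta$ is built from $(\tilde u,S,\tilde Y)$ as $\zeta$ is from $(u,S,Y)$, then
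\[ \|\zeta^{\mathrm c}-\tilde\zeta^{\mathrm c}\|_2\le C\ve\,(\|u-\tilde u\|_2+\|v-1\|_\tau). \]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the defect.} Consider matrices $k$ whose entries $k_{lj}\in\mc H$ are invariant of weight $\rho_j/\rho_l$, with the norm
\[ |k|^2=\sum_{l,j}\min(1,\rho_j/\rho_l)\|k_{lj}\|_2^2 . \]
Then $|k^*|=|k|$, so the map $\ms D\zeta=u^*\zeta+\zeta^*u$ is bounded. The factor $\min(1,\rho_j/\rho_l)$ is at most $C\ve^2$ if $l$ is top and $j$ is not, or if $j$ is bottom and $l$ is not. We call these positions \emph{negligible}.

Let $\zeta$ be real and $k=\ms D\zeta$. Since $uku^*=\zeta u^*+u\zeta^*$, reality gives
\[ \sum_i\rho_i(uku^*)_{ii}=\sum_j\rho_jk_{\bar j\bar j}. \]
If $k=y1_{I_-}$, this reads $\sum_a\rho_a^{-1}\Psi_{aa}(y)=\sum_a\rho_ay$, which forces $y=0$. Put $\pi k=k-k_{\bar1\bar1}1_{I_-}$. It is therefore enough to solve $\pi\ms D\zeta=0$.

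\emph{Step 2: an approximate right inverse.} Let $k=k^*=\pi k$. Form $k^\triangle$ from $k$ as follows: delete the block $I_-\times I_-$, delete the entries with $\rho_l>\rho_j$, and halve those with $\rho_l=\rho_j$. Then $\|k^\triangle\|_2\le|k|$, and $\ms D(uk^\triangle)$ is $k$ without its bottom block. To reach that block, set
\[ x_{bc}=\epsilon_b\epsilon_c\frac{\sqrt{\rho_b\rho_c}}{\rho_b+\rho_c}\,k_{\bar c\bar b},\qquad Z_{ab}=\sum_f\big(\Psi_{af}(x_{fb})-\Psi_{fb}(x_{af})\big). \]
Then $x^*=x$ and $Z^*=-Z$. Regarding $UZ$ as a matrix supported on the top columns, we get $\ms D(UZ)=0$. Define the real matrix
\[ \ms Rk=(1+\Theta)(uk^\triangle+UZ). \]

The matrix $\Theta(uk^\triangle)$ has zero top columns. By \eqref{eq:theta}, the $(m,\bar j)$ entry of $u^*\Theta(uk^\triangle)$ is a sum over $l$ of $\Psi_{m\bar l}$ applied to vectors of norm $\|k^\triangle_{lj}\|_2$. If $m$ is top, the position is negligible. If neither $m$ nor $l$ is top, Lemma \ref{lem:koop}(1) applies. If $l$ is top, then so is $j$, and the position is negligible unless $m$ is bottom. Hence
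\[ \pi\ms D\Theta(uk^\triangle)=\ms Nk+O(\ve|k|), \]
where the bounded map $\ms N$ depends only on the top block of $k$ and takes values in the bottom block. In particular $\ms N^2=0$.

Similarly, $u^*\Theta(UZ)$ is supported in negligible positions and in the bottom block. By \eqref{eq:theta}, \eqref{eq:adj} and Lemma \ref{lem:koop}(2), its $(\bar c,\bar b)$ entry is
\[ -\frac{\epsilon_b\epsilon_c}{\sqrt{\rho_b\rho_c}}\sum_a\rho_a\Psi_{ca}^\dagger(Z_{ba})
=\epsilon_b\epsilon_c\sqrt{\rho_c/\rho_b}\,\Big(x_{bc}-\delta_{bc}\sum_a\omega_ax_{aa}\Big)+O(\ve|k|). \]
After adding the adjoint and applying $\pi$, we obtain the bottom block of $k$ up to $O(\ve|k|)$.

Thus $\ms T=\pi\ms D\ms R$ equals $1+\ms N+\ms E$ with $\|\ms E\|\le C\ve$, and
\[ \ms T^{-1}=\sum_{m\ge0}\big(-(1-\ms N)\ms E\big)^m(1-\ms N). \]
We define $\zeta^{\mathrm c}=-\ms R\ms T^{-1}\pi\ms D\zeta^0$. Then $\pi\ms D\zeta=0$.

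\emph{Step 3: the initial defect.} The top columns of $\zeta^0$ contribute nothing to $\ms D\zeta^0$. Its bottom columns are linear combinations, with bounded coefficients, of the columns $Y_{ba}u_{\bar a}$. Let $z,z'$ be covariant columns over $M$, with $z$ of type $l$. Freeness and \eqref{eq:col} give
\[ \|z^*\zeta^0_j\|_2^2=\omega_l\|z\|_2^2\quad(j\in I_0),\qquad \|z^*Y_{ba}z'\|_2^2=\omega_l\|z\|_2^2\|Y_{ba}\|_2^2\|z'\|_2^2 . \]
Moreover, $\omega_l\min(1,\rho_j/\rho_l)\le\ve^2$ for $j\notin I_+$. So $|\ms D\zeta^0|\le C\ve$. The operators $\ms R,\ms N,\ms E$ raise the degree by a bounded amount, and (1) follows.

The same formulas control the effect of replacing $u$ by $\tilde u$. Lemma \ref{lem:koop}(3) controls the effect of then replacing $Y$ by $\tilde Y$, because the entries of $Y-\tilde Y$ lie in $\mc K$. We obtain
\begin{equation}\label{eq:lip0}
|\ms D\zeta^0-\tilde{\ms D}\tilde\zeta^0|\le C\ve\,(\|u-\tilde u\|_2+\|v-1\|_\tau).
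\end{equation}

\emph{Step 4: proof of (2).} Call a vector of $\mc H$ \emph{pure} if it belongs to $L^2(Q*\Gamma_0)$. Let $y$ be pure, invariant and homogeneous. Then $E_M(y^*y)$ and $E_M(yy^*)$ are invariant elements of $Q$, hence scalars. So $\|zy\|_2=\|yz\|_2=\|z\|_2\|y\|_2$ for $z\in M$.

The maps $\ms D$ and $\ms R$ are built from bounded maps not involving $u$ and from the contractions $y\mapsto u_ly$, $y\mapsto yu_l$ and $z\mapsto u_l^*z$. All of these preserve purity. Replacing $u$ by $\tilde u$ changes their value on a pure unit vector by at most $C\|u-\tilde u\|_2$. For the last map, write $z=uy$ and use $(u-\tilde u)^*u=\tilde u^*(\tilde u-u)$.

Put $k=\pi\ms D\zeta^0$ and $\tilde k=\pi\tilde{\ms D}\tilde\zeta^0$. Then
\[ \tilde\zeta^{\mathrm c}-\zeta^{\mathrm c}=(\ms R-\tilde{\ms R})\ms T^{-1}k+\tilde{\ms R}\tilde{\ms T}^{-1}(\tilde{\ms T}-\ms T)\ms T^{-1}k+\tilde{\ms R}\tilde{\ms T}^{-1}(k-\tilde k). \]
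The vector $\ms T^{-1}k$ is pure and has norm at most $C\ve$. Together with \eqref{eq:lip0}, this gives (2).
\end{proof}

\subsection{Flows}
The entries of $u^*\zeta$ have scalar $Q$-valued inner products, so $\zeta$ is bounded by (N1). Since $\zeta$ is real and $u^*\zeta+\zeta^*u=0$, the rules
\[ \delta(u)=\zeta,\qquad \delta(X)=0,\qquad\delta(Y)=0 \]
define a $*$-derivation from the polynomials in $u,X,Y$ into $Q*\Gamma_0$. It is equivariant and preserves weights.

Let $\delta_r^m$ denote $u^{\ot n}$ with its $r$-th factor replaced by $\zeta^m$. For $\eta\in H_n$ and any set $R$ of positions, we claim that
\begin{equation}\label{eq:sqrt}
\Big\|\sum_{r\in R}\delta_r^m\eta\Big\|_2\le C\sqrt{(m+1)|R|}\;(C\ve)^m\|\eta\| .
\end{equation}
Indeed, $\vp((\delta_r^m)^*\delta_r^m)$ is the scalar matrix $\vp((\zeta^m)^*\zeta^m)$ acting in position $r$. Since $\eta\in H_n$, the first $r-1$ factors have spin exactly $r-1$. So the left leg of $\delta^m_r\eta$ has spin within $C(m+1)$ of $r$, and terms with $|r-r'|>C(m+1)$ are orthogonal. This proves the claim. By equivariance and \eqref{eq:schur}, the same bound holds for the corresponding map on $A_n$, with respect to $\|\cdot\|_2$.

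\begin{prop}\label{prop:flow}
There is a one-parameter group $\beta_t$ of equivariant automorphisms of $Q*\Gamma_0$, fixing $\Gamma_0$, such that
\[ \beta_t(x)=x+t\,\delta x+\tfrac{t^2}2\delta^2x+o(t^2)\quad\text{in }L^2\qquad(x\in A). \]
The vector $\delta^2x$ lies in the chaoses of order $0$ and $2$. Its part of order $0$ is $-\mc Lx$, where $\langle\mc Lx,x'\rangle=\langle\delta x,\delta x'\rangle$ for $x'\in A$.
\end{prop}

\begin{proof}
We first show that $\vp\circ\delta=0$. For $y\in A$, write $\delta y=\sum_x\partial_xy$, where $x$ runs over the noise generators and their adjoints, without repetition, and $\partial_xy\in\overline{QxQ}\cong L^2(Q)\ot L^2(Q)$. The functional $(h\ot h)\partial_x$ is invariant and vanishes at $1$, so it is zero. If $y$ is centered, it follows that $\partial_xy$ is the sum of a term with both legs centered, a term $x\,m_x(y)$ and a term $m_x'(y)\,x$. Here $m_x(y)$ and $m'_x(y)$ are centered, and they lie in $A$ by equivariance.

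Now apply $\vp\circ\delta$ to an alternating word of centered homogeneous letters from $A$ and $\Gamma_0$. By freeness, a nonzero contribution requires the new letter $x$ to pair with an adjacent noise letter $z$, and $z$ must be the middle letter of the word. Let $y$ and $y'$ be its left and right neighbours. The total is a multiple of
\[ \sum_x\Big(\vp(zx)\,h(y\,m_x(y'))+\vp(xz)\,h(m'_x(y)\,y')\Big)=\mu(y)\sum_x\vp(zx)\,(h\ot h)\partial_x(y'y)=0, \]
where we used the KMS condition. Hence $\delta$ is skew-symmetric on $L^2(Q*\Gamma_0)$.

The chaos of order $p$ is a sum of copies of $L^2(Q)^{\ot(p+1)}$. Let $\mc N$ act on it as $1+p$ plus the sum of the spins. The polynomials are the finite sums of eigenvectors of $\mc N$. By skew-symmetry and parity, $\delta=\delta_+-\delta_+^\dagger$, where $\delta_+$ raises $p$ by one. It does so by applying $\delta$ to each of the $p+1$ legs.

Split $\delta_+=\sum_m\delta_+^m$ according to $\zeta=\sum_m\zeta^m$. The operator $\delta_+^m$ changes $\mc N$ by at most $C(m+1)$. By \eqref{eq:sqrt} and the Cauchy--Schwarz inequality, its norm on $\{\mc N=n\}$ is at most $C\sqrt{m+1}\,(C\ve)^mn$. Therefore
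\[ \|\delta\psi\|\le C\|\mc N\psi\|,\qquad |\langle\delta\psi,\mc N\psi\rangle+\langle\mc N\psi,\delta\psi\rangle|\le C\|\mc N^{1/2}\psi\|^2 . \]
By Nelson's commutator theorem \cite[Theorem X.37]{RS}, $H=-\ii\delta$ is essentially self-adjoint. It commutes strongly with the modular operator, because $\delta$ preserves weights.

We now apply a theorem of Bratteli and Haagerup \cite{BH}, \cite[Theorem 3.2.61]{BR}. It concerns a self-adjoint operator $H$ that kills the cyclic and separating vector and commutes strongly with the modular operator. If the elements $x$ of the algebra for which $[H,x]$ is in the algebra give a core for $H$, then $e^{\ii tH}$ normalizes the algebra. The polynomials form such a core, so we may put $\beta_t=\operatorname{Ad}e^{\ii tH}$. Equivariance follows from that of $\delta$. The expansion holds because $\delta x$ is in the domain of $\mc N$.
\end{proof}

By equivariance, $\mc Lu=uK$ with $K=\vp(\zeta^*\zeta)$. This scalar matrix commutes with $\rho$, and $K=1+O(\ve)$.

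\subsection{Contraction}
A \emph{configuration} consists of an algebra $M$ with an action of $O_F^+$ and two free decompositions
\[ M=Q_0*P=W^*(u)*B . \]
Here $Q_0$ and $W^*(u)$ are equivariant copies of $Q$, $B$ is a noise fixed by the action, and $P$ is a noise that is globally invariant. We start with $M=Q_0=W^*(u)$.

A \emph{step} depends on $t\ge0$ and on a unitary $g\in\mc B(M)$. It replaces $M$ by $M*\Gamma_0$, $u$ by $\beta_t(u)$, $B$ by $B*\Gamma_0$, and $P$ by
\[ P'=W^*(P,S,Y_0),\qquad S=uX,\quad Y_0=gYg^*. \]
By Section 3.1 and Proposition \ref{prop:flow}, the result is again a configuration. For unitaries $y\in\mc B(M)$, put
\[ D=\dist(u,P)^2,\qquad D_0=\sum_{j\in I_0}\dist(u_j,P)^2,\qquad f(y)=\|Uy-E_P(Uy)\|_\tau^2 . \]
Since $E_P$ commutes with $\Theta_j$, the columns $u_a$ and $u_{\bar a}$ are equally far from $P$. Hence
\begin{equation}\label{eq:compare}
f(y)\le C(D+\|y-1\|_\tau^2),\qquad D\le C(D_0+f(y)+\|y-1\|_\tau^2).
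\end{equation}

\begin{lem}\label{lem:step}
Put $\mc E=D+\|y-1\|_\tau^2+\|g-1\|_\tau^2$. In one step, the quantities $D_0$ and $f(y)$ increase by at most
\[ t^2(-D_0+C\ve\mc E)+o(t^2)\quad\text{and}\quad t^2\big(-f(y)+f(g^*)+\|gy-1\|_\tau^2+C\ve\mc E\big)+o(t^2), \]
respectively. The terms $o(t^2)$ depend only on $F$.
\end{lem}

\begin{proof}
The projection $E_{P'}$ preserves the chaoses over $M$. On the first chaos generated by $S$ and $Y_0$, it applies $E_P$ to both legs. Let $\zeta_+$ denote the top columns of $\zeta$. By Proposition \ref{prop:flow}, the increment of $f(y)$ is
\[ t^2\Big(\|(1-E_{P'})(\zeta_+y)\|_\tau^2-\operatorname{Re}\big\langle(1-E_P)(Uy),(1-E_P)(UKy)\big\rangle_\tau\Big)+o(t^2). \]
The inner product equals $f(y)+O(\ve\mc E)$, since $K=1+O(\ve)$.

To treat $\zeta^{\mathrm c}$, form $M*_PM$, and mark the elements of the second copy with tildes. Adjoin freely one copy of $S$ and $Y_0$. Then $\|u-\tilde u\|_2^2=2D$ and $\tilde Y=vYv^*$ with $v=\tilde g^*g$. Proposition \ref{prop:cocycle}(2) gives
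\[ 2\dist(\zeta^{\mathrm c},P')^2=\|\zeta^{\mathrm c}-\tilde\zeta^{\mathrm c}\|_2^2\le C\ve^2\mc E . \]
Also, $E_M(\zeta^{\mathrm c*}\zeta^{\mathrm c})$ is a scalar matrix of norm at most $C\ve^2$. So $\|\zeta_+^{\mathrm c}(y-1)\|_\tau^2\le C\ve^2\mc E$.

Finally, $\zeta^0_+y=\ii(Ug^*)Y_0(gy)$. Its squared distance to $P'$ is
\[ 1-\|E_P(Ug^*)\|_\tau^2\,\|E_P(gy)\|_\tau^2\le f(g^*)+\|gy-1\|_\tau^2 . \]
This proves the second bound. The first is proved in the same way, using that the middle columns of $\zeta^0$ lie in $P'$.
\end{proof}

The next lemma says that the error in $U$ is, up to a small remainder, a unitary factor.

\begin{lem}\label{lem:gauge}
After one step with $t=0$, there is a unitary $w\in\mc B(M)$ with $\|w-1\|_\tau^2\le CD$ and $f(w^*)\le C\ve^2D$.
\end{lem}

\begin{proof}
Consider the matrices over $M$ indexed by $I\sqcup I_+$ whose four blocks have the form $uxu^*$, $ux$, $xu^*$ and $x$. In each case, $x$ has invariant entries $x_{lj}$ of weight $\rho_j/\rho_l$. These matrices form a finite von Neumann algebra with trace
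\[ \Tr z=\sum_{i\in I}\omega_{\bar i}\vp(z_{ii})+\sum_{a\in I_+}\omega_a\vp(z_{aa}). \]
Entrywise application of $E_P$ is a trace-preserving conditional expectation on it. In this proof, all norms refer to $\Tr$.

The projection $p_0=UU^*=1-\sum_{j\notin I_+}u_ju_j^*$ has trace $\omega_+=\Tr1_{I_+}$. By \eqref{eq:col}, $\|p_0-E_Pp_0\|^2\le C\ve^2D$. So a spectral projection $p$ of $E_Pp_0$ satisfies
\[ |\Tr p-\Tr p_0|\le\|p-p_0\|^2\le\gamma:=C\ve^2D . \]
The polar part $V_1$ of $pE_P(U)$ satisfies $\|V_1-U\|^2\le CD$ and $\Tr(1_{I_+}-V_1^*V_1)\le CD$.

Now make a step with $t=0$, which does not change $D$. Let $S_+$ be the matrix of top columns of $S$. By its covariances, $(p-V_1V_1^*)S_+(1-V_1^*V_1)$ is a rectangular circular element. Its polar part $V_2$ therefore has maximal rank. Hence $V=V_1+V_2$ is a partial isometry over the new $P$ with
\[ VV^*\le p,\qquad\Tr(1_{I_+}-V^*V)\le\gamma,\qquad\|V-U\|^2\le CD . \]

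Let $w^*$ be a unitary with $U^*V=w^*|U^*V|$. We have $\|(1-p_0)V\|^2\le\gamma$ and
\[ \|w^*-U^*V\|^2\le\Tr(1_{I_+}-V^*p_0V)\le2\gamma . \]
So $\|Uw^*-V\|\le3\sqrt\gamma$, and both estimates follow.
\end{proof}

\begin{prop}\label{prop:contract}
For every $\gamma>0$ there is an automorphism $\beta$ of $Q*\Gamma_\Lambda$ such that $\dist(u,\beta(\Gamma_\Lambda))<\gamma$.
\end{prop}

\begin{proof}
We show that finitely many steps reduce $D$ from any value $D_{\rm in}>0$ to at most $D_{\rm in}/2$. Take $w$ from Lemma \ref{lem:gauge}. Fix an integer $k$ and a number $T\ge1$. Using the principal argument, put $y_s=w^{s/k-1}$ for $0\le s\le k$. Then
\[ \|y_s-1\|_\tau^2\le CD_{\rm in},\qquad\|y_s^*y_{s+1}-1\|_\tau^2\le Ck^{-2}D_{\rm in}. \]

We run $k$ phases, numbered $s=0,\dots,k-1$. Phase $s$ consists of $\lceil T/t^2\rceil$ steps with $g=y_s^*$. Let $\bar D$ be the maximum of $D+D_{\rm in}$ over all these steps. In the estimates below we omit terms that tend to $0$ with $t$.

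By Lemma \ref{lem:step} with $y=y_s$, the quantity $f(y_s)$ increases by at most $C\ve T\bar D$ during phase $s$. By the same lemma with $y=y_{s+1}$, at the end of that phase we have
\[ f(y_{s+1})\le Ce^{-T}\bar D+\max f(y_s)+Ck^{-2}D_{\rm in}+C\ve\bar D, \]
where the maximum is taken over the phase. By induction, throughout phase $s$, and at the very end for $s=k$,
\[ f(y_s)\le C(\ve^2+k^{-1})D_{\rm in}+Ck(e^{-T}+\ve T)\bar D . \]
Similarly, $D_0\le e^{-nt^2}D_{\rm in}+C\ve\bar D$ after $n$ steps.

None of these constants depends on $k$ or $T$. Choose $k$ large, then $T$ large, and then require $\ve$ to be small, all in terms of $N$ and $\omega_*$. By \eqref{eq:compare}, we first get $\bar D\le CD_{\rm in}$. Since $y_k=1$, we then get $D\le D_{\rm in}/2$ at the end, provided that $t$ is small.

Iterating, we reach a configuration $Q_0*P=W^*(u)*B$ with $D<\gamma^2$. After taking the free product with $\Gamma_\Lambda$, both $P$ and $B$ become copies of $\Gamma_\Lambda$. The two decompositions then differ by the required automorphism.
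\end{proof}

\subsection{Absorption}
Since $N\ge3$, we can fix an index $i\notin\{1,\bar1\}$. The element
\[ x_k=\frac{\alpha^{*k}(u_{i\bar i}+u_{i\bar i}^*)\alpha^k}{\|\alpha^{*k}(u_{i\bar i}+u_{i\bar i}^*)\alpha^k\|_2} \]
is self-adjoint and has weight $1$. It is a combination of at most two reduced monomials, with middle letter $y_0\in\{u_{i\bar i},u_{\bar ii}\}$. We will show that for large $k$ it evolves like a free Ornstein--Uhlenbeck process. From here on $F$ is fixed, and constants may depend on it, except in expressions of the form $C\ve$.

Consider monomials normalized in $L^2$ of two kinds: kind I, proportional to $\alpha^{*j}y_0\alpha^k$, and kind II, proportional to $\alpha^m$. Limits are taken as $j$, $k-j$ and $m$ tend to infinity.

\begin{lem}\label{lem:rankone}
These monomials are uniformly bounded. There is a positive invertible $\chi\in Q$ of weight $1$, with $h(\chi^2)=1$ and the following property. Let $p\in A$ be homogeneous. Let $\ell,\ell'$ be such monomials, with the same $k$ if both are of kind I, and with $\mu(\ell)/\mu(\ell')$ bounded above and below. If both are of kind II, assume that $\ell^*p\ell'$ has weight $1$. Then
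\[ \|\ell^*p\ell'-h(\ell^*p\ell')\chi^2\|_2\to0 . \]
\end{lem}

\begin{proof}
Lemma \ref{lem:RD} gives $\sum_{r\ge R}\|\ell^{(r)}\|\le C(\lambda^{-R}+\lambda^{j-k})$, without the second term for kind II. This proves boundedness. It also allows us to replace $\ell^*$ by $\sum_{r<R}(\ell^{(r)})^*$ with $R$ fixed. If $\ell$ has length $n$, then $(\ell^{(r)})^*$ is the term of \eqref{eq:fusion} that contracts the last $n-r$ letters of $\ell^*$.

If $\ell$ is of kind I and $\ell'$ is of kind II, then $p\ell'$ eventually has spin less than $n-R$, so these terms vanish. The reverse case follows by taking adjoints.

Suppose that the kinds agree. By \eqref{eq:fusion}, $p\ell'$ is a sum of boundedly many terms $u^{n'}_{\xi\eta}$, with $n'=n+O(1)$. Here $\xi$ is obtained by applying $p_{n'}$ to a tensor of bounded length followed by a final segment of the row word of $\ell'$. The vector $\eta$ has the same description with the column word.

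By \eqref{eq:VV}, we may replace $\xi$ and $\eta$ by tensors that end exactly in the last $k+1$ letters of these words for kind I, and in any fixed number of letters $e_{\bar1}$ for kind II. The resulting error is $o(1)$. Indeed, the replacement preserves eigenvalues of $\rho$, and the bound in the proof of Lemma \ref{lem:RD} holds on the full tensor powers.

By \eqref{eq:contract}, applying $(\ell^{(r)})^*$ now gives a multiple of
\[ W_{r,r'}=u^{r+r'}_{\xi_0\xi_0},\qquad\xi_0=p_{r+r'}(e_1^{\ot r}\ot e_{\bar1}^{\ot r'}),\quad r'=n'-n+r . \]
This multiple vanishes unless $r'=r$. For kind I, this is because the two letters $y_0$ must be contracted with each other. For kind II, it is because $W_{r,r'}$ has weight $\lambda^{2(r-r')}$. For $r'=r$, \eqref{eq:contract} shows that the multiple is
\[ \gamma_{n,r}=c^{n,n}_{n-r}\,d_nd_{n-r}^{-1}\lambda^{-r} \]
times the multiple for $r=0$. The latter is $h(\ell^*p\ell')+o(1)$.

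For $v_n=\alpha^n/\|\alpha^n\|_2$, the same computation is exact and gives $v_n^*v_n=\sum_r\gamma_{n,r}W_{r,r}$. Each $\gamma_{n,r}$ converges as $n\to\infty$, and the tails of these sums are uniformly small. So $v_n^*v_n$ converges in $L^2$. By Lemma \ref{lem:RD}, its limit $\chi^2$ is bounded and invertible.
\end{proof}

Let $\Gamma_1$ be the free product of $\Gamma_0$ with two further semicircular generators $s'$ and $s''$.

\begin{lem}\label{lem:OU}
Put $\kappa_k=\|\delta x_k\|_2^2$. Then $\kappa_k/k$ has a positive limit, and $\|\mc Lx_k-\kappa_kx_k\|_2=o(k)$. There are elements $s_k$ of the first chaos of $Q*\Gamma_1$, orthogonal to $Qs''Q$ and with the covariances of a standard semicircular generator, such that
\[ \|\delta x_k-\sqrt{\kappa_k}\,\chi s_k\chi\|_2=o(\sqrt k). \]
\end{lem}

\begin{proof}
By \eqref{eq:sqrt}, we may replace $\zeta$ by $\sum_{m\le L}\zeta^m$, prove the estimates for fixed $L$, and then let $L\to\infty$. Put $\delta_r=\sum_{m\le L}\delta^m_r$.

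\emph{Step 1: the drift.} On $A_n$, the operator $\mc L$ acts on the column vector $\eta$ by the compression to $H_n$ of $\sum K_{rr'}$. Here $K_{rr'}=\vp(\delta_r^*\delta_{r'})$, and the sum is over $|r-r'|\le C(L+1)$. The matrix $K_{rr'}$ acts only on the positions from $r$ to $r'$, in a way that depends only on $r-r'$.

Give $u_{lj}$ the degree $[j]$, and give $X_{lj}$ and $Y_{lj}$ the degree $[j]-[l]$, in the group $\Z^I/\langle[j]+[\bar j]\rangle$. The state vanishes in nonzero degrees, and the $j$-th column of each $\zeta^m$ has degree $[j]$ by construction. So $K_{rr'}$ preserves total degree, and it acts as a scalar on constant strings of $e_1$ or of $e_{\bar1}$. Consequently,
\[ \mc Lx_k=k(\kappa_++\kappa_-)x_k+O_L(1), \]
where $\kappa_+$ and $\kappa_-$ are the limits of $\|\sum_r\delta_re_j^{\ot n}\|_2^2/n$ for $j=1$ and $j=\bar1$. The vectors $\delta^0_re_1^{\ot n}$ are orthonormal, because their right legs have spin $n-r$. Hence $\kappa_+\ge1-C\ve$ by \eqref{eq:sqrt}. This proves the first two claims.

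\emph{Step 2: the covariance.} A vector $\Xi$ in the first chaos defines a normal functional $\omega_\Xi$ on $Q\bar\ot JQJ$. We claim that for $\Xi_k=\kappa_k^{-1/2}\delta x_k$, the states $\omega_{\Xi_k}$ converge in norm to $\omega_{\chi s'\chi}$.

By \eqref{eq:sqrt}, we may ignore the letters of $x_k$ within distance $\sqrt k$ of its middle or its ends. Every other letter, at distance $j+1$ from the middle, contributes to $\delta x_k$ a bounded number of terms
\[ c\;\frac{\ell_1^*p_1}{\|\ell_1^*\|_2}\;x\;p_2\ell_2 . \]
Here $x$ is a noise generator or its adjoint, and $p_1,p_2$ belong to a fixed finite set of homogeneous polynomials. One of $\ell_1,\ell_2$ is of kind I and the other is of kind II. Both have weight comparable to $\lambda^{2(j-k)}$. The coefficients $c$ are bounded by \eqref{eq:schur}.

Terms with different $x$ generate orthogonal bimodules. The mixed functional of two terms with the same $x$ is a tensor product of two functionals. After applying $J$ to the right legs, the KMS condition shows that each of these is a bounded multiple of
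\[ z\mapsto(\mu(\ell')/\mu(\ell))^{1/2}\,h(z\,\ell^*p\ell'), \]
with $p$ in a fixed finite set. This bound and the one obtained by exchanging the two terms show that the mixed functional has norm at most $C_L\lambda^{-|j-j'|}$. So it suffices to consider pairs with $|j-j'|$ bounded.

For such a pair, at least one of the two functionals involves a monomial of kind I. By Lemma \ref{lem:rankone}, that functional is asymptotically a multiple of $h(\,\cdot\,\chi^2)$. The multiple is zero unless its element $\ell^*p\ell'$ has weight $1$. If the weight is $1$, then the element in the other functional also has weight $1$, because all terms of $\delta x_k$ do. Lemma \ref{lem:rankone} then applies to the other functional as well. Thus $\omega_{\Xi_k}$ is asymptotically a multiple of $\omega_{\chi s'\chi}$. Both are states, so the claim follows.

\emph{Step 3: an exact generator.} The vector $\Xi=\chi^{-1}\Xi_k\chi^{-1}$ is fixed by $J$ and by the modular group, and $\|\omega_\Xi-\omega_{s'}\|\to0$. The space $\overline{Qs'Q}$ is the standard form of $Q\bar\ot JQJ$, with cyclic and separating vector $s'$. Let $\xi$ be the vector in its natural cone that represents $\omega_\Xi$. By uniqueness, $\xi$ is fixed by $J$ and by the modular group. By the Powers--St\o rmer inequality, $\|\xi-s'\|_2^2\le\|\omega_\Xi-\omega_{s'}\|$.

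Define a bimodular isometry $W$ on $\overline{Qs'Q}$ by $W\xi=\Xi$, and by the identity on the orthogonal complement of the bimodule generated by $\xi$. It commutes with $J$ and with the modular group. Then $s_k=Ws'$ has the required properties.
\end{proof}

\begin{prop}\label{prop:absorb}
For every finite set of generators of $\Gamma_\Lambda$ and every $\gamma>0$, there is an automorphism $\beta$ of $Q*\Gamma_\Lambda$ such that $\|\beta(u)-u\|_2<\gamma$ and $\dist(z,\beta(Q))<\gamma$ for each $z$ in the set.
\end{prop}

\begin{proof}
\emph{Step 1: one semicircular generator.} Fix $k$, write $\kappa=\kappa_k$, and let $t$ be small. Put $M^0=Q$, $M^{n+1}=M^n*\Gamma_1$ and $u^{[0]}=u$. Let $u^{[n+1]}=\beta_t(u^{[n]})$, where the flow is that of $W^*(u^{[n]})$ and the new copy of $\Gamma_1$. Then $W^*(u^{[n]})$ is freely complemented in $M^n$ by a noise.

Let $x^n$, $\chi^n$ and $s^{n+1}$ be the copies of $x_k$, $\chi$ and $s_k$ associated with $u^{[n]}$. By (N2), $s^{n+1}$ is a generator of a noise that freely complements $M^n$ in $M^{n+1}$. Hence all the $s^n$ are generators of a noise that freely complements $Q$.

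Put $\theta=1-\kappa t^2/2$. By Proposition \ref{prop:flow} and Lemma \ref{lem:OU},
\[ x^{n+1}=\theta x^n+t\sqrt\kappa\,\chi^ns^{n+1}\chi^n+r_n+r_n', \]
where $r_n\in M^n$ and $r_n'\in M^{n+1}\ominus M^n$ satisfy
\[ \|r_n\|_2\le\gamma_k\kappa t^2+o(t^2),\qquad\|r'_n\|_2\le\gamma_kt\sqrt\kappa+O(t^2), \]
with $\gamma_k\to0$ as $k\to\infty$.

Make $m=\lceil T/(\kappa t^2)\rceil$ steps. We let $t\to0$, then $k\to\infty$, and then $T\to\infty$. Since $E_Q(u^{[n]})=u(1-t^2K/2+o(t^2))^n$, we have $\|u^{[n]}-u\|_2^2\le CT/\kappa+o(1)$ for $n\le m$. So $u^{[n]}\to u$ and $\chi^n\to\chi$ in $L^2$, uniformly in $n\le m$.

Now sum the recursion. The terms $r_n$ contribute at most $2\gamma_k+o(1)$. The terms $r'_n$ are orthogonal and contribute at most $\gamma_k+o(1)$. The errors made in replacing $\chi^n$ by $\chi$ are also orthogonal, and $\|\theta^mx^0\|_2\le e^{-T/2}$. Let $s$ be the normalization of
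\[ \sum_{n<m}\theta^{m-1-n}t\sqrt\kappa\,s^{n+1}, \]
a sum whose variance tends to $1-e^{-T}$. We conclude that $\|x^m-\chi s\chi\|_2\to0$. Therefore $s$ is arbitrarily close to $(\chi^m)^{-1}x^m(\chi^m)^{-1}\in W^*(u^{[m]})$.

After an orthogonal change of the $s^n$, the element $s$ is a generator of a noise complementing $Q$. Taking the free product with $\Gamma_\Lambda$ gives the required automorphism.

\emph{Step 2: finite sets.} Suppose that the statement holds for each of two finite sets. Write $\Gamma_\Lambda$ as the free product of two copies of itself, one containing each set. Choose $\beta_1$ and $\beta_2$ for these copies, each extended by the identity on the other copy. If $\beta_2$ is chosen after $\beta_1$ and with a sufficiently small tolerance, then $\beta_1\beta_2$ works for the union. So it remains to treat one generator of an arbitrary weight $\mu\in\Lambda$.

\emph{Step 3: arbitrary weights.} By Lemma \ref{lem:RD}, the polar parts of the elements $u_{\bar aj}$, $j\notin I_+$, are isometries of weight $\rho_j/\rho_a$. Modulo the group generated by these weights, all the $\rho_l$ are congruent. So $\rho_j\rho_l\equiv\rho_j\rho_{\bar j}=1$, and that group is $\Lambda$. Thus $Q$ contains homogeneous isometries $v,v'$ with $\mu(v')/\mu(v)=\mu$.

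Let $z$ be a circular element made from two semicircular generators. By Steps 1 and 2, the statement holds for $z$, and hence for $v^*zv'$. The latter element has the covariances of a generator of weight $\mu$. By (N2), an automorphism fixing $Q$ carries it to a multiple of the given generator. Conjugating $\beta$ by this automorphism finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume first that \eqref{eq:H} holds with $\ve$ small enough. Proposition \ref{prop:absorb} and Lemma \ref{lem:intertwine} give $Q\cong Q*\Gamma_\Lambda$. Given finitely many generators of $\Gamma_\Lambda$, apply Proposition \ref{prop:contract} to $Q$ and the remaining generators, and extend $\beta$ by the identity. Lemma \ref{lem:intertwine} then gives $\Gamma_\Lambda\cong\Gamma_\Lambda*Q$. Hence $Q\cong\Gamma_\Lambda$.

Now suppose that the theorem fails for some $N$. Then there is a sequence of counterexamples with $\|F\|\to\infty$, and so $d\to\infty$. Pass to a subsequence along which each $\omega_i$ converges. Let $I_+$ be the set of indices with a positive limit, which is nonempty because $\sum_i\omega_i=1$. Let $\omega_*$ be half of the least positive limit. Then \eqref{eq:H} eventually holds for every $\ve>0$, which is a contradiction.
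\end{proof}

\section{Some Applications and Consequences}\label{sect:appl}

\subsection{Classification}
By \cite{Sh97}, $\Gamma_\Lambda$ is a full factor whose invariant $\mathrm{Sd}$ equals $\Lambda$. This solves the isomorphism problem in the range of Theorem \ref{thm:main}.

\begin{cor}
Let $F$ and $F'$ have sizes $N,N'\ge3$, with $\|F\|\ge C_N$ and $\|F'\|\ge C_{N'}$. Then $L^\infty(O_F^+)\cong L^\infty(O_{F'}^+)$ if and only if $\Lambda_F=\Lambda_{F'}$. Every $\Gamma_\Lambda$ with $\Lambda$ finitely generated arises in this way, in all sufficiently large sizes.
\end{cor}

For the last statement, let the eigenvalues of $F^*F$ consist of generators of $\Lambda$, one very large element of $\Lambda$, the inverses of all these, and at least one copy of $1$. In particular, the von Neumann algebra remembers neither $N$ nor the quantum dimension.

\subsection{Free decompositions}
The centralizer of the free quasi-free state on $\Gamma_\Lambda$ is $L(\F_\infty)$ \cite{Sh97}. We therefore obtain the following contrast with Theorem \ref{thm:BV}.

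\begin{cor}
Under the hypothesis of Theorem \ref{thm:main}, the centralizer of the Haar state is isomorphic to $L(\F_\infty)$. Moreover, $(L^\infty(O_F^+),h)$ is isomorphic to its own infinite free power, and to its free product with $L(\F_\infty)$.
\end{cor}

\subsection{Concluding remarks}
The assumption $N\ge3$ enters only through the choice of the index $i$ in Section 3.4. It is necessary, since the algebra is of type I for $N=2$. We have not estimated $C_N$. It is natural to ask whether Theorem \ref{thm:main} holds for every non-unitary $F$ of size at least $3$. Our argument does not reach that far. The contraction in Proposition \ref{prop:contract} needs the correction $\zeta^{\mathrm c}$ to have a small Lipschitz constant, and we have no such bound when $F$ is close to a unitary matrix.

\begin{thebibliography}{99}

\bibitem{Ba96} T. Banica, {\it Th\'eorie des repr\'esentations du groupe quantique compact libre $O(n)$}, C. R. Acad. Sci. Paris S\'er. I Math. 322 (1996), 241--244.

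\bibitem{Ba97} T. Banica, {\it Le groupe quantique compact libre $U(n)$}, Comm. Math. Phys. 190 (1997), 143--172.

\bibitem{BaCo} T. Banica and B. Collins, {\it Integration over compact quantum groups}, Publ. Res. Inst. Math. Sci. 43 (2007), 277--302.

\bibitem{BDV} J. Bichon, A. De Rijdt and S. Vaes, {\it Ergodic coactions with large multiplicity and monoidal equivalence of quantum groups}, Comm. Math. Phys. 262 (2006), 703--728.

\bibitem{Br} M. Brannan, {\it Strong asymptotic freeness for free orthogonal quantum groups}, arXiv:1309.0772.

\bibitem{BK} M. Brannan and K. Kirkpatrick, {\it Quantum groups and generalized circular elements}, arXiv:1505.05137.

\bibitem{BV} M. Brannan and R. Vergnioux, {\it Orthogonal free quantum group factors are strongly 1-bounded}, arXiv:1703.08134.

\bibitem{BH} O. Bratteli and U. Haagerup, {\it Unbounded derivations and invariant states}, Comm. Math. Phys. 59 (1978), 79--95.

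\bibitem{BR} O. Bratteli and D. W. Robinson, {\it Operator algebras and quantum statistical mechanics 1}, 2nd ed., Springer, 1987.

\bibitem{DC} K. De Commer, {\it A note on the von Neumann algebra underlying some universal compact quantum groups}, arXiv:0907.3863.

\bibitem{DFY} K. De Commer, A. Freslon and M. Yamashita, {\it CCAP for universal discrete quantum groups}, arXiv:1306.6064.

\bibitem{ES} M. \'Emery and W. Schachermayer, {\it On Vershik's standardness criterion and Tsirelson's notion of cosiness}, S\'eminaire de Probabilit\'es XXXV, Springer, 2001.

\bibitem{Ke} W. S. Kendall, {\it Nonnegative Ricci curvature and the Brownian coupling property}, Stochastics 19 (1986), 111--129.

\bibitem{KW} R. Kumar R and M. Wirth, {\it Operator-valued twisted Araki--Woods algebras}, arXiv:2406.06179.

\bibitem{OAI} OpenAI, {\it An isomorphism of the free group factors}, preprint (2026), github.com/openai/math.

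\bibitem{RS} M. Reed and B. Simon, {\it Methods of modern mathematical physics II}, Academic Press, 1975.

\bibitem{Sh97} D. Shlyakhtenko, {\it Free quasi-free states}, Pacific J. Math. 177 (1997), 329--368.

\bibitem{Sh99} D. Shlyakhtenko, {\it $A$-valued semicircular systems}, J. Funct. Anal. 166 (1999), 1--47.

\bibitem{Sh26} D. Shlyakhtenko, {\it On the II$_1$ factors of Fuchsian groups}, arXiv:2609.11074.

\bibitem{VV} S. Vaes and R. Vergnioux, {\it The boundary of universal discrete quantum groups, exactness, and factoriality}, Duke Math. J. 140 (2007), 35--84.

\bibitem{VW} A. Van Daele and S. Wang, {\it Universal quantum groups}, Internat. J. Math. 7 (1996), 255--263.

\bibitem{Ve07} R. Vergnioux, {\it The property of rapid decay for discrete quantum groups}, J. Operator Theory 57 (2007), 303--324.

\bibitem{Ve12} R. Vergnioux, {\it Paths in quantum Cayley trees and $L^2$-cohomology}, Adv. Math. 229 (2012), 2686--2711.

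\bibitem{Vo} D. Voiculescu, {\it Cyclomorphy}, Int. Math. Res. Not. (2002), 299--332.

\end{thebibliography}
\end{document}
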